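\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\FF}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\VV}{\mathrm V}
\newcommand{\BB}{\mathrm B}
\newcommand{\HH}{\mathrm H}
\newcommand{\ee}{\mathbf e}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Interlacing in Boij--S\"oderberg theory and invariants of differential modules}
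\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Banks's Boij--S\"oderberg conjecture for differential modules, in any number of variables and over any field.

More precisely, the Betti vector of a degree zero differential module with finite length homology is, in a unique way, a positive combination of pure vectors whose degree sequences interlace, and the Eisenbud--Erman pairing supplies all the inequalities on such vectors. The same cone occurs over every graded ring with a linear Noether normalization. We also treat differentials of nonzero degree, and deduce that a compact $N$-manifold with an almost free action of an $n$-torus has total Betti number at least $\exp(n^2/(N+n+1))$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A differential module is a module with an endomorphism of square zero. Every complex becomes one when its homological grading is forgotten, and Avramov, Buchweitz and Iyengar \cite{ABI} showed that deep theorems about free complexes survive this loss. It is not clear that Boij--S\"oderberg theory \cite{BS,EFW,ES} should survive it. That theory describes Betti tables up to scalar multiple by means of alternating sums, and a differential module provides no signs.

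Nevertheless, Banks \cite{Banks} conjectured that the Betti vector of a degree zero differential module with finite length homology over a polynomial ring is a positive combination of vectors that come from pure resolutions. She proved this in one variable. In this paper we prove the conjecture in general. We also find a canonical form for the decomposition, and the inequalities that define the cone.

Our method is that of Eisenbud and Erman \cite{EE}. They pair a free complex with a sheaf on projective space to obtain a complex over $\kk[t]$, where positivity is elementary, and then show that the resulting inequalities bound a fan of pure tables. Banks extended the pairing to differential modules. What was missing was the fan, since the usual one is built from the homological grading. We show that the right fan comes from a classical triangulation of the hypersimplex.

In Part I we set up the pairing and derive the inequalities (\S\ref{sec:notation}--\ref{sec:A}).

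In Part II we construct the fan (\S\ref{sec:interlacing}) and prove the decomposition and duality theorems (\S\ref{sec:proof}).

In Part III we pass to other graded rings (\S\ref{sec:rings}) and other degrees of the differential (\S\ref{sec:degree}), and we give an application to the toral rank problem (\S\ref{sec:torus}).

\subsection*{Decomposing Betti Vectors}
Let $\kk$ be a field, and let $S=\kk[x_1,\dots,x_n]$, with $n\geq1$, and $A=\kk[t]$ have the standard grading. Until \S\ref{sec:degree}, a \defi{differential module} is a graded module $D$ with a degree zero endomorphism $\partial$ such that $\partial^2=0$. Its homology is $\HH(D)=\ker\partial/\operatorname{im}\partial$. We call $D$ \defi{minimal} if it is finitely generated and free, and the entries of $\partial$ have positive degree.

By work of Brown and Erman \cite{BE}, every finitely generated differential $S$-module is quasi-isomorphic to a minimal one, which is unique up to isomorphism. The \defi{Betti vector} $\beta(D)$ records the number $\beta_j(D)$ of generators of degree $j$ of this minimal module. It lies in $\VV=\bigoplus_{j\in\ZZ}\QQ\ee_j$. We write $\BB(S)\subseteq\VV$ for the cone spanned by the Betti vectors of differential modules with finite length homology.

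A \defi{degree sequence} is a sequence of integers $d=(d_0<\dots<d_n)$. Its \defi{pure vector} is
\[
\pi(d)=\sum_{i=0}^n\frac{\ee_{d_i}}{\prod_{l\ne i}|d_i-d_l|}.
\]
Up to a scalar, this is the Betti vector of a pure resolution of type $d$, regarded as a differential module. Two degree sequences $d$ and $d'$ \defi{interlace} if, possibly after exchanging them,
\[
d_0\leq d_0'\leq d_1\leq d_1'\leq\dots\leq d_n\leq d_n'.
\]

\begin{theorem}[Decomposition Theorem]\label{thm:main}
Let $D$ be a finitely generated differential $S$-module with finite length homology. Then $\beta(D)$ has a unique expression as a positive rational combination of pure vectors whose degree sequences interlace pairwise. The extremal rays of $\BB(S)$ are exactly the rays spanned by the pure vectors.
\end{theorem}

Banks's conjecture is the existence statement without the interlacing condition.

\begin{example}
We display a Betti vector as $(\beta_0,\beta_1,\dots)$. Let $S=\kk[x,y]$, let $K$ be the Koszul complex on $x,y$, and let $D=K\oplus K(-2)$. The obvious decomposition of $\beta(D)=(1,2,2,2,1)$ uses the sequences $(0,1,2)$ and $(2,3,4)$, which do not interlace. The decomposition of Theorem~\ref{thm:main} is
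\[
\tfrac13(2,3,0,1,0)+\tfrac13(1,0,3,2,0)+\tfrac13(0,2,3,0,1)+\tfrac13(0,1,0,3,2),
\]
with degree sequences $(0,1,3)$, $(0,2,3)$, $(1,2,4)$ and $(1,3,4)$.
\end{example}

\subsection*{The Duality with Vector Bundles}
For a vector bundle $\cE$ on $\PP^{n-1}$ and $v\in\VV$, set
\[
\gamma_j(\cE)=\sum_q h^q(\cE(-j))\qquad\text{and}\qquad v\cdot\cE=\sum_j v_j\gamma_j(\cE)\,\ee_j.
\]
This is the numerical form of the pairing. Banks showed that it gives necessary conditions on Betti vectors. We show that they are sufficient.

\begin{theorem}\label{thm:duality}
For $v\in\VV$, the following are equivalent:
\begin{enumerate}
\item $v\in\BB(S)$;
\item $v\cdot\cE\in\BB(A)$ for every vector bundle $\cE$ on $\PP^{n-1}$;
\item the entries of $v$ are nonnegative, and
\[
v_j\,|p(j)|\leq\sum_{k\neq j}v_k\,|p(k)|
\]
for every $j\in\ZZ$ and every real polynomial $p$ of degree less than $n$.
\end{enumerate}
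\end{theorem}

Thus the Herzog--K\"uhl equations are replaced by triangle inequalities, and no other conditions are needed.

\begin{example}
Let $n=2$. No positive multiple of $(1,1,1,0,1)$ is the Betti vector of a differential module with finite length homology: for $j=4$ and $p(x)=x-1$, the inequality in (3) would read $3\leq2$.
\end{example}

\subsection*{Other Graded Rings}
For free complexes, the cone of Betti tables depends very little on the ring. This was proved in \cite{EE} in the presence of an Ulrich sheaf, and by Iyengar, Ma and Walker \cite{IMW} without that hypothesis. The same holds here.

\begin{cor}\label{cor:rings}
Let $S\subseteq R$ be a finite extension of nonnegatively graded rings with $R_0=\kk$, and let $1\leq c\leq n$. The Betti vectors of the minimal differential $R$-modules $D$ with $\dim\HH(D)\leq n-c$ span the cone $\BB(\kk[x_1,\dots,x_c])$.
\end{cor}

\subsection*{Torus Actions}
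Let $T=(S^1)^n$. By an \defi{almost free $T$-space} we mean a nonempty finite $T$-CW complex with finite stabilizers, such as a compact manifold with a smooth almost free action. Halperin's toral rank conjecture \cite{Hal} predicts that such a space $X$ has $\dim H^*(X;\QQ)\geq2^n$. The published bounds known to us that hold for all actions grow linearly in $n$ \cite{AP,Am}. Zoller \cite{Zol} improved them, in terms of the dimension of $X$, by applying Boij--S\"oderberg theory for modules.

The Betti numbers of $X$ form the Betti vector $b(X)\in\VV$ of a differential module in which the variables have degree $2$ and the differential has degree $1$. We determine these vectors asymptotically. For integers $j_0<\dots<j_n$ whose consecutive differences are odd, set
\[
\rho(j)=\sum_{i=0}^n\frac{\ee_{j_i}}{\prod_{l\neq i}|j_i-j_l+i-l|}.
\]

\begin{theorem}\label{thm:torus}
If $X$ is an almost free $T$-space, then $b(X)$ is a positive rational combination of vectors $\rho(j)$. Conversely, every such combination that is supported in degrees $\geq2$ is a limit of positive multiples of vectors $b(X)$, with $T$ acting freely on $X$.
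\end{theorem}

\begin{cor}\label{cor:toral}
Let $X$ be an almost free $T$-space with $H^i(X;\QQ)=0$ for $i>N$, and set $M=\lfloor (N+n)/2\rfloor$. Then
\[
\dim H^*(X;\QQ)\ \geq\ \sqrt{\binom{M+n}{n}\Big/\binom{M}{n}}\ \geq\ \exp\Bigl(\frac{n^2}{N+n+1}\Bigr).
\]
\end{cor}

The bound is exponential in $n$ when $N=O(n)$, and it is $2^{n-o(n)}$ when $N-n=o(n)$. It does not prove Halperin's conjecture. In fact, Iyengar and Walker \cite{IW} showed that the bound $2^n$ fails for the differential modules to which our argument applies.

\section*{\underline{Part I: Pairing Differential Modules with Vector Bundles}}

\section{Notation}\label{sec:notation}
Throughout, $R$ denotes a finite graded extension of $S$ as in Corollary~\ref{cor:rings}. The case $R=S$ suffices for Theorems~\ref{thm:main} and \ref{thm:duality}. We write $f\colon\Proj R\to\PP^{n-1}$ for the induced finite map, and $\cO(1)=f^*\cO_{\PP^{n-1}}(1)$. For a vector bundle $\cE$ on $\Proj R$, we define $\gamma_j(\cE)$ and $v\cdot\cE$ by the formulas above.

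We identify a degree sequence with the set of its entries. Lagrange interpolation shows that
\begin{equation}\label{eqn:HK}
\sum_{x\in d}\frac{p(x)}{\prod_{y\in d\setminus\{x\}}(x-y)}=0,
\qquad\text{or equivalently}\qquad
\sum_{i=0}^n(-1)^i\pi(d)_{d_i}\,p(d_i)=0,
\end{equation}
for every polynomial $p$ of degree less than $n$.

We need two constructions of Eisenbud and Schreyer \cite{ES}, both valid over any field. First, for every degree sequence $d$ there is a nonzero $S$-module of finite length whose $i$th module of syzygies is generated in degree $d_i$, for $0\leq i\leq n$. Its Betti numbers are proportional to the entries of $\pi(d)$. The direct sum of the terms of its minimal resolution is a minimal differential module, so
\begin{equation}\label{eqn:pure}
\pi(d)\in\BB(S).
\end{equation}

Second, let $s\colon(\PP^1)^{n-1}\to\PP^{n-1}$ be the finite flat map given by multiplying binary linear forms, so that $s^*\cO(1)=\cO(1,\dots,1)$. For a set $Z=\{z_1,\dots,z_{n-1}\}$ of $n-1$ integers, let
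\[
\cE_Z=s_*\cO(z_1-1,\dots,z_{n-1}-1)\qquad\text{and}\qquad p_Z(x)=\prod_{z\in Z}(x-z).
\]
The bundle $\cE_Z$ is supernatural, and the K\"unneth formula gives
\begin{equation}\label{eqn:gamma}
\gamma_k(\cE_Z)=|p_Z(k)|.
\end{equation}
For $j\notin Z$ we define the linear functional
\[
\chi_{j,Z}(v)=\sum_{k\neq j}v_k\,|p_Z(k)|-v_j\,|p_Z(j)|.
\]

Finally, a short exact sequence of differential vector spaces gives an exact triangle in homology. Hence the dimension of any one of the three homology spaces is at most the sum of the other two dimensions.

\section{The pairing}\label{sec:pairing}
The construction of \cite[\S2]{EE} multiplies each entry of degree $e$ in a differential by $t^e$, tensors with a sheaf, and pushes forward to $\Spec A$. Its extension to differential $S$-modules is due to Banks \cite{Banks}. We give a concrete version that also works over $R$.

Let $D$ be a minimal differential $R$-module, and let $D_{\leq j}$ be the free summand spanned by the generators of degree at most $j$. Minimality says that $\partial D_{\leq j}\subseteq D_{\leq j-1}$. Let $\check C=\bigoplus_q\check C^q$ denote the \v{C}ech complex for the cover of $\Proj R$ by the $n$ affine open sets $x_i\neq0$, and let $\delta$ be its differential.

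\begin{defn}
For a vector bundle $\cE$ on $\Proj R$, let $\Phi(D,\cE)$ be the graded $A$-module whose component of degree $j$ is
\[
\Phi(D,\cE)_j=\check C\bigl(\widetilde{D_{\leq j}}\otimes\cE\bigr).
\]
The variable $t$ acts through the inclusions $D_{\leq j}\subseteq D_{\leq j+1}$. The differential is $\delta+(-1)^q\partial$ on $\check C^q$.
\end{defn}

Since $\delta$ and $\partial$ commute, this is a differential $A$-module. It is zero in degrees $j\ll0$, and $t$ acts on it injectively. For any differential $A$-module $G$ with these two properties we set $\beta_j(G)=\dim\HH(G/tG)_j$. This agrees with the earlier definition when $G$ is minimal. We call $G$ \defi{generically exact} if $\HH(G_j)=0$ for $j\gg0$.

\begin{prop}\label{prop:pairing}
We have $\beta(\Phi(D,\cE))=\beta(D)\cdot\cE$. If $\HH(D)$ has finite length, then $\Phi(D,\cE)$ is generically exact.
\end{prop}

\begin{proof}
The quotient $D_{\leq j}/D_{\leq j-1}$ is $R(-j)^{\beta_j(D)}$ with zero differential. So the degree $j$ part of $\Phi(D,\cE)/t\Phi(D,\cE)$ is a sum of $\beta_j(D)$ copies of the \v{C}ech complex of $\cE(-j)$. This proves the formula.

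For $j\gg0$ we have $D_{\leq j}=D$. If $\HH(D)$ has finite length, then $\widetilde D$ has no homology, and neither does $\widetilde D\otimes\cE$, since $\cE$ is flat. Taking sections on an affine open set is exact, so each $\check C^q(\widetilde D\otimes\cE)$ has no homology with respect to $\pm\partial$. These are the quotients of a finite filtration of $\Phi(D,\cE)_j$ by differential subspaces. Hence $\Phi(D,\cE)_j$ has no homology.
\end{proof}

\section{Differential modules on $\kk[t]$}\label{sec:A}
The partial Euler characteristics of \cite[\S4]{EE} are not defined for differential modules. The following inequality, which is found in \cite{Banks} for finitely generated modules, takes their place.

\begin{prop}\label{prop:A}
Let $G$ be a generically exact differential $A$-module on which $t$ acts injectively, with $G_j=0$ for $j\ll0$ and all $\beta_j(G)$ finite. Then
\[
\beta_j(G)\leq\sum_{k\neq j}\beta_k(G)\qquad\text{for all }j.
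\]
\end{prop}

\begin{proof}
Set $h_k=\dim\HH(G_k)$. The exact sequence $0\to G_{k-1}\to G_k\to(G/tG)_k\to0$ shows that each of $h_{k-1}$, $h_k$ and $\beta_k(G)$ is at most the sum of the other two. Since $h_k=0$ for $k\ll0$, we get $h_{j-1}\leq\sum_{k<j}\beta_k(G)$. Since $h_k=0$ for $k\gg0$, we get $h_j\leq\sum_{k>j}\beta_k(G)$. Now use $\beta_j(G)\leq h_{j-1}+h_j$.
\end{proof}

Propositions~\ref{prop:pairing} and \ref{prop:A}, together with \eqref{eqn:gamma}, give the positivity that we need.

\begin{cor}\label{cor:positivity}
Let $D$ be a minimal differential $R$-module with finite length homology, and let $\cE$ be a vector bundle on $\Proj R$. Then
\[
\beta_j(D)\gamma_j(\cE)\leq\sum_{k\neq j}\beta_k(D)\gamma_k(\cE)\qquad\text{for all }j.
\]
In particular, every $\chi_{j,Z}$ is nonnegative on $\BB(S)$.\qed
\end{cor}

\section*{\underline{Part II: The Cone of Betti Vectors}}

\section{Interlacing degree sequences}\label{sec:interlacing}
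An \defi{interlacing family} is a finite set of degree sequences that interlace pairwise. Such a family is totally ordered by termwise comparison, and any two of its members satisfy
\begin{equation}\label{eqn:separate}
d_i\leq d'_{i+1}\qquad\text{for }0\leq i<n.
\end{equation}
An \defi{interlacing decomposition} of a real vector $v$ is an expression $v=\sum c_d\,\pi(d)$, where $d$ runs over an interlacing family and the $c_d$ are positive real numbers. The zero vector has the empty decomposition.

Our goal in this section and the next is the following numerical statement.

\begin{theorem}\label{thm:fan}
Let $J\subseteq\ZZ$ be a finite set with at least $n+2$ elements. Let $P\subseteq\RR^J$ be the cone defined by the inequalities
\begin{equation}\label{eqn:P}
v_j\geq0\qquad\text{and}\qquad\chi_{j,Z}(v)\geq0,
\end{equation}
for $j\in J$ and $Z\subseteq J\setminus\{j\}$ with $|Z|=n-1$. Every $v\in P$ has a unique interlacing decomposition. If $v$ is rational, then so are the coefficients.
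\end{theorem}

The proof has three steps. We show that the cones spanned by interlacing families do not overlap, that the functionals in \eqref{eqn:P} vanish on the boundary cones, and that the cones fill $P$.

For a nonnegative vector $v\in\RR^J$, write $|v|=\sum_jv_j$. Let
\[
Q_v\colon[0,|v|)\to J
\]
be the nondecreasing, right continuous step function that takes the value $j$ on an interval of length $v_j$. The first lemma shows that $Q_v$ remembers the missing signs. Its sign argument is modeled on the classical proof that canonical points in $L^1$-approximation are unique.

\begin{lemma}\label{lem:unique}
A vector $v$ has at most one interlacing decomposition.
\end{lemma}

\begin{proof}
We may assume that $v\neq0$. Given an interlacing decomposition $v=\sum c_d\pi(d)$, define its \defi{columns} by
\[
v^i=\sum_dc_d\,\pi(d)_{d_i}\,\ee_{d_i}\qquad\text{for }0\leq i\leq n.
\]
They are nonzero and their sum is $v$. Set $y_i=|v^0|+\dots+|v^{i-1}|$, so that $0=y_0<y_1<\dots<y_{n+1}=|v|$.

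By \eqref{eqn:separate}, the support of $v^i$ lies weakly to the left of the support of $v^{i+1}$. Thus $v^i_j$ is the length of the subset of $[y_i,y_{i+1})$ on which $Q_v=j$. In particular, $v$ and the $y_i$ determine the columns. Let $\sigma$ be the function equal to $(-1)^i$ on $[y_i,y_{i+1})$. By \eqref{eqn:HK},
\begin{equation}\label{eqn:moments}
\int_0^{|v|}\sigma(y)\,p(Q_v(y))\,dy=0\qquad\text{whenever }\deg p<n.
\end{equation}

Consider a second interlacing decomposition of $v$, with data $y_i'$ and $\sigma'$. We claim that $y_i=y_i'$ for all $i$. If not, let $m$ be the first index at which they differ. Then $1\leq m\leq n$, and we may assume that $y_m<y_m'$. Let $r=(r_0<\dots<r_n)$ be the least degree sequence in the first decomposition, and set
\[
p(x)=\prod_{i=m+1}^n(r_i-x).
\]
This polynomial has degree $n-m<n$.

We have $Q_v(y_i)=r_i$, so $r_i\leq Q_v\leq r_{i+1}$ on $[y_i,y_{i+1})$, where $r_{n+1}=\infty$. It follows that $(-1)^m\sigma\,p(Q_v)\geq0$ on $[y_m,|v|)$. The function $\sigma-\sigma'$ vanishes on $[0,y_m)$, and at every other point it equals $0$ or $2\sigma$. Therefore
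\[
(-1)^m(\sigma-\sigma')\,p(Q_v)\geq0
\]
everywhere. On a small interval to the right of $y_m$ this function equals $2p(r_m)>0$. So its integral is positive, contradicting \eqref{eqn:moments} for $\sigma$ and $\sigma'$. This proves the claim.

The two decompositions therefore have the same least degree sequence, namely $r=(Q_v(y_0),\dots,Q_v(y_n))$. Subtract $c\,\pi(r)$ from both, where $c$ is the smaller of the two coefficients of $\pi(r)$. The lemma follows by induction on the total number of terms.
\end{proof}

The second lemma matches the boundary cones with supernatural bundles.

\begin{lemma}\label{lem:boundary}
Suppose that every member of a nonempty interlacing family is contained in $J$ and contains $j$. Then there is a set $Z\subseteq J\setminus\{j\}$ of $n-1$ integers such that $\chi_{j,Z}(\pi(d))=0$ for every $d$ in the family.
\end{lemma}

\begin{proof}
Let $u(x)=1/(j-x)$, and order $\ZZ\setminus\{j\}$ by declaring that $x\preceq y$ if $u(x)\leq u(y)$. In this order the integers greater than $j$ come first and those less than $j$ come second, each group in its usual order. For $d$ in the family, list the elements of $d\setminus\{j\}$ as $a_1(d)\prec\dots\prec a_n(d)$.

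We claim that $a_i(d)\preceq a_{i+1}(d')$ for all members $d,d'$ and all $1\leq i<n$. Since $d$ and $d'$ interlace, the numbers $|d\cap I|$ and $|d'\cap I|$ differ by at most $1$ for each interval $I\subseteq\ZZ$. Since $|d|=|d'|$, the same holds when $I$ is the complement of an interval. The set $I=\{x\neq j: x\preceq a_{i+1}(d')\}$ is of one of these two kinds. It contains $i+1$ elements of $d'$, and hence at least $i$ elements of $d$. This proves the claim.

For $1\leq i<n$, let $z_i$ be the largest of the $a_i(d)$ with respect to $\preceq$. Then $z_1\prec\dots\prec z_{n-1}$, and every $d$ in the family satisfies
\begin{equation}\label{eqn:roots}
a_1(d)\preceq z_1\preceq a_2(d)\preceq\dots\preceq z_{n-1}\preceq a_n(d).
\end{equation}
Set $Z=\{z_1,\dots,z_{n-1}\}$.

Fix $d$, write $a_i=a_i(d)$, and consider the first sum in \eqref{eqn:HK} with $p=p_Z$. Using the identity $x-y=(u(x)-u(y))(j-x)(j-y)$, we may write the term indexed by $a_i$ as
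\[
\frac{p_Z(a_i)}{(a_i-j)\prod_{l\neq i}(a_i-a_l)}
=-\frac{p_Z(j)}{\prod_{l=1}^n(j-a_l)}\cdot
\frac{\prod_{k=1}^{n-1}\bigl(u(a_i)-u(z_k)\bigr)}{\prod_{l\neq i}\bigl(u(a_i)-u(a_l)\bigr)}.
\]
The first factor on the right does not depend on $i$. In the second factor, the denominator has sign $(-1)^{n-i}$, and by \eqref{eqn:roots} the numerator is zero or has that sign too.

Thus the nonzero terms indexed by $d\setminus\{j\}$ all have the same sign. The whole sum is zero, so the absolute value of the term indexed by $j$ is the sum of the absolute values of the others. This is the equation $\chi_{j,Z}(\pi(d))=0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:fan}]
Uniqueness is Lemma~\ref{lem:unique}. It implies that the pure vectors of an interlacing family are linearly independent, since the positive and negative parts of a relation would be two decompositions of one vector. Pure vectors are rational, so the last assertion follows. It remains to prove existence.

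For $x\in\RR^J$ set $h(x)=\frac1{n+1}\sum_jx_j$, and let
\[
C=\{x\in\RR^J: 0\leq x_j\leq h(x)\text{ for all }j\}.
\]
This is the cone over a hypersimplex. Let $C^\circ$ be the open subset on which all the inequalities are strict. It contains $(1,\dots,1)$, because $|J|\geq n+2$.

Fix $x\in C$ and write $h=h(x)$. For $0\leq\theta<h$, set
\[
d(x,\theta)=\bigl(Q_x(\theta),\,Q_x(\theta+h),\,\dots,\,Q_x(\theta+nh)\bigr).
\]
The level sets $I_j=Q_x^{-1}(j)$ are half-open intervals of length at most $h$, so $d(x,\theta)$ is strictly increasing. Since $Q_x$ is nondecreasing, these sequences form an interlacing family. Let $c_d(x)$ be the length of the set of $\theta$ with $d(x,\theta)=d$, and define
\[
\Psi\colon C\to\RR^J,\qquad\Psi(x)=\sum_dc_d(x)\,\pi(d).
\]
It suffices to show that $\Psi(C)=P$. Pure vectors satisfy \eqref{eqn:P}, by \eqref{eqn:HK} and the triangle inequality, so $\Psi(C)\subseteq P$. Let $P^\circ$ be the convex set on which all the inequalities \eqref{eqn:P} are strict. We make three observations.

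(i) \emph{The set $\Psi(C)$ is closed.} The number $c_d(x)$ is the length of $[0,h)\cap\bigcap_i(I_{d_i}-ih)$. The endpoints of these intervals are linear in $x$, so $\Psi$ is continuous and commutes with positive scalars. Also $\Psi(x)\neq0$ for $x\neq0$. Thus $\Psi(C)$ is the cone over a compact set that does not contain $0$.

(ii) \emph{The set $\Psi(C^\circ)$ is open and lies in $P^\circ$.} By construction, $x_j=\sum_{d\ni j}c_d(x)$. By Lemma~\ref{lem:unique}, the vector $\Psi(x)$ determines the $c_d(x)$, so $\Psi$ is injective. Invariance of domain shows that $\Psi(C^\circ)$ is open in $\RR^J$. The functionals in \eqref{eqn:P} are nonzero, so any open set contained in $P$ lies in $P^\circ$.

(iii) \emph{If $x\in C\setminus C^\circ$, then $\Psi(x)\notin P^\circ$.} If $x_j=0$ for some $j$, then no $d(x,\theta)$ contains $j$, and $\Psi(x)_j=0$. Otherwise $x_j=h>0$ for some $j$. Then every $d(x,\theta)$ contains $j$, and Lemma~\ref{lem:boundary} gives a set $Z$ with $\chi_{j,Z}(\Psi(x))=0$.

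It follows that $\Psi(C)\cap P^\circ=\Psi(C^\circ)$ is nonempty, open and closed in the connected set $P^\circ$. Hence $P^\circ\subseteq\Psi(C)$. Since $P^\circ$ is nonempty, its closure is $P$, and (i) gives $P=\Psi(C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $v\in\BB(S)$, and choose a finite set $J$ of at least $n+2$ integers that contains its support. By Corollary~\ref{cor:positivity}, $v$ lies in $P$. Theorem~\ref{thm:fan} gives the decomposition and its uniqueness.

Together with \eqref{eqn:pure}, this shows that the pure vectors span $\BB(S)$. Each of them is extremal, because no other pure vector is supported inside its support.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
By Corollary~\ref{cor:positivity}, Theorem~\ref{thm:fan} and \eqref{eqn:pure}, the cone $\BB(S)$ is defined in $\VV$ by the inequalities $v_j\geq0$ and $\chi_{j,Z}(v)\geq0$. So (3) implies (1). Pure vectors satisfy (3) by \eqref{eqn:HK}, so (1) implies (3).

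The case $n=1$ says that $\BB(A)$ consists of the nonnegative vectors in which no entry exceeds the sum of the others. Hence (1) implies (2), by Corollary~\ref{cor:positivity}. Conversely, applying (2) to $\cE_Z$ with $j\notin Z$ gives $v_j\geq0$ and $\chi_{j,Z}(v)\geq0$. So (2) implies (1).
\end{proof}

\begin{remark}
Interlacing families are the sorted collections of Sturmfels \cite{Stu}. They are the simplices of a triangulation of the hypersimplex, which Lam and Postnikov \cite{LP} identified with the triangulation of Stanley \cite{Sta}. The map $\Psi$ carries it to our fan. Thus the part of $\BB(S)$ supported in $J$ has one maximal simplicial cone for each permutation of $|J|-1$ letters with $n$ descents.
\end{remark}

\section*{\underline{Part III: Other Rings and Other Degrees}}

\section{Finite extensions of $S$}\label{sec:rings}
The scheme $\Proj R$ need not carry bundles that satisfy \eqref{eqn:gamma} up to a scalar. As in \cite{IMW}, we use the Frobenius map to make the error negligible. Changes of rings are controlled by the following lemma, a special case of a result of \cite{ABI}.

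\begin{lemma}\label{lem:contractible}
Let $D$ be a minimal differential $R$-module, and let $D'$ be a localization of $D$ with $\HH(D')=0$. Then there is a linear map $\eta\colon D'\to D'$ with $\partial\eta+\eta\partial=1$. Consequently, for any $R$-algebra $R'$, the support of $\HH(D\otimes_RR')$ lies in the preimage of the support of $\HH(D)$.
\end{lemma}

\begin{proof}
We define $\eta$ on a homogeneous basis of $D$, in order of increasing degree. If $g$ is a basis element, then $\partial g$ lies in the span of earlier ones, where the identity already holds. Hence $\partial\eta\partial g=\partial g$, so $g-\eta\partial g$ is a cycle. Choose $\eta(g)$ with $\partial\eta(g)=g-\eta\partial g$. The last statement holds because the identity is preserved by base change.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
Take a minimal differential module over $\kk[x_1,\dots,x_c]$ with finite length homology, and tensor it with $R$. The Betti vector is unchanged. By Lemma~\ref{lem:contractible}, the homology is supported on $V(x_1,\dots,x_c)$, which has dimension $n-c$. This gives one inclusion.

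For the other, let $D$ be a minimal differential $R$-module with $\dim\HH(D)\leq n-c$. We may assume that $\kk$ is infinite and, after a linear change of variables, that $\HH(D)/(x_{c+1},\dots,x_n)\HH(D)$ has finite length. The ring $R'=R/(x_{c+1},\dots,x_n)$ is a finite extension of $\kk[x_1,\dots,x_c]$, and $D\otimes_RR'$ has finite length homology by Lemma~\ref{lem:contractible}. So we may assume that $c=n$. By Theorem~\ref{thm:fan} and \eqref{eqn:pure}, it suffices to prove that $\chi_{j,Z}(\beta(D))\geq0$.

Suppose first that $\kk$ has positive characteristic, and let $q$ be a power of the characteristic. Raising the entries of $\partial$ to the $q$th power gives a minimal differential module with $\beta_k(D)$ generators in degree $qk$. Its homology has finite length, by Lemma~\ref{lem:contractible}. Pairing it with $\cE=f^*\cE_{qZ}$, we obtain from Corollary~\ref{cor:positivity} that
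\begin{equation}\label{eqn:frobenius}
\beta_j(D)\,\gamma_{qj}(\cE)\leq\sum_{k\neq j}\beta_k(D)\,\gamma_{qk}(\cE).
\end{equation}

Let $\cW=s^*f_*\cO_{\Proj R}$, a coherent sheaf of some rank $w>0$ on $(\PP^1)^{n-1}$. By the projection formula, $\gamma_{qk}(\cE)$ is the total dimension of the cohomology of
\[
\cW(-1,\dots,-1)\otimes\cO(z_1-k,\dots,z_{n-1}-k)^{\otimes q}.
\]
For some $e$ there is an injection $\cO(-e,\dots,-e)^w\to\cW$ whose cokernel has dimension at most $n-2$. After twisting by the $q$th power of a fixed line bundle, a sheaf of that dimension has cohomology of dimension $O(q^{n-2})$. The K\"unneth formula therefore gives
\[
\gamma_{qk}(\cE)=w\,q^{n-1}|p_Z(k)|+O(q^{n-2}).
\]
Dividing \eqref{eqn:frobenius} by $wq^{n-1}$ and letting $q\to\infty$ gives $\chi_{j,Z}(\beta(D))\geq0$.

Now suppose that $\kk$ has characteristic zero. Apply Lemma~\ref{lem:contractible} to $D[1/x_i]$ and clear denominators. This gives an integer $m$ and matrices $\eta_i$ over $R$ with $\partial\eta_i+\eta_i\partial=x_i^m$. Choose homogeneous algebra generators of $R$ of positive degree, including the $x_i$. For a finitely generated subring $\Lambda\subseteq\kk$, let $R_\Lambda\subseteq R$ be the $\Lambda$-algebra that they generate. If $\Lambda$ is large enough, then $R_\Lambda$ is finite over $\Lambda[x_1,\dots,x_n]$ and contains the entries of $\partial$ and of the $\eta_i$.

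Let $\kappa$ be the residue field of a maximal ideal of $\Lambda$; it is finite. Surjectivity on spectra is preserved by base change, so $R_\Lambda\otimes_\Lambda\kappa$ is a finite extension of $\kappa[x_1,\dots,x_n]$. Over this ring, $\partial$ defines a minimal differential module with Betti vector $\beta(D)$, whose homology is killed by the $x_i^m$. The previous case now applies.
\end{proof}

\section{Differentials of nonzero degree}\label{sec:degree}
In this section the variables of $S$ have degree $w\geq1$, and $\partial$ has degree $a\in\ZZ$. Minimal differential modules and their Betti vectors are defined as before. For a degree sequence $d$ and $c\in\ZZ$, set
\[
\pi_{w,a}(c,d)=\sum_{i=0}^n\pi(d)_{d_i}\,\ee_{c+wd_i-ia}.
\]

\begin{theorem}\label{thm:degree}
The Betti vectors of the minimal differential $S$-modules of degree $a$ with finite length homology span the same rational cone as the vectors $\pi_{w,a}(c,d)$.
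\end{theorem}

Here we use the pairing through the following consequence of it \cite[Corollary~0.3 and Theorem~3.1]{EE}. Suppose that $S$ has the standard grading and that $\GG$ is a bounded complex of finitely generated graded modules with finite length homology. Then the table $\beta_{i,m}(\GG)=\dim\Tor_i(\GG,\kk)_m$ is a positive rational combination of Betti tables of homologically shifted pure resolutions of finite length modules. The same is true when the variables have degree $w$, since a graded complex then splits according to degrees modulo $w$.

\begin{proof}
If $\FF$ is a pure resolution with $\FF_i$ generated in degree $c+wd_i$, then $\bigoplus_i\FF_i(ia)$ is a minimal differential module of degree $a$. Its Betti vector is a positive multiple of $\pi_{w,a}(c,d)$. This gives one inclusion.

Conversely, let $D$ be minimal of degree $a$ with finite length homology. Unfold it to the doubly infinite complex with terms $\FF_i=D(-ia)$, and let $Z_i\subseteq\FF_i$ be the module of cycles. For $L\gg0$, the bounded complex
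\[
\GG=[\,Z_0\gets\FF_1\gets\dots\gets\FF_L\gets Z_L\,],
\]
with $Z_0$ in homological degree $0$, has finite length homology. It is filtered by three pieces: the module $Z_0$, the minimal free complex $[\FF_1\gets\dots\gets\FF_L]$, and the module $Z_L$ in homological degree $L+1$. The first has $\Tor_i(-,\kk)=0$ for $i>n$, and the third has $\Tor_i(-,\kk)=0$ for $i\leq L$. Hence
\begin{equation}\label{eqn:middle}
\beta_{i,m}(\GG)=\beta_{m-ia}(D)\qquad\text{for }n+2\leq i\leq L-1.
\end{equation}

Define the \defi{fold} of a table $B$ to be $\sum_{i,m}B_{i,m}\ee_{m-ia}$. Each column in the range \eqref{eqn:middle} folds to $\beta(D)$, and each shifted pure table folds to a positive multiple of some $\pi_{w,a}(c,d)$.

Decompose $\beta(\GG)$ into shifted pure tables. Let $v_L$ be the fold of the sum of those summands that lie entirely in the range \eqref{eqn:middle}. A pure table occupies $n+1$ consecutive columns, so these summands account for all of column $i$ whenever $2n+2\leq i\leq L-n-1$. Thus, entry by entry,
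\[
(L-3n-2)\,\beta(D)\leq v_L\leq L\,\beta(D).
\]
Only finitely many of the vectors $\pi_{w,a}(c,d)$ are supported inside the support of $\beta(D)$, and $v_L$ lies in the cone that they span. This cone is rational polyhedral, so it contains $\beta(D)=\lim v_L/L$.
\end{proof}

For $w=1$ and $a=0$ this is a second proof of Banks's conjecture, though it gives neither the interlacing nor the duality.

\section{Almost free torus actions}\label{sec:torus}
Now let $S=H^*(BT;\QQ)$, with variables of degree $2$. The degrees $j_i=c+2d_i-i$ run over all increasing sequences with odd consecutive differences, and $\pi_{2,1}(c,d)=2^n\rho(j)$.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
The minimal Hirsch--Brown model of $X$ is a minimal differential module of degree $1$, with underlying module $S\otimes H^*(X;\QQ)$ and homology $H_T^*(X;\QQ)$; see \cite{AP}. Since the stabilizers are finite, $H^*_T(X;\QQ)\cong H^*(X/T;\QQ)$ is finite dimensional. The first statement now follows from Theorem~\ref{thm:degree}.

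For the converse, let $v$ be a positive rational combination of vectors $\rho(j)$ with $j_0\geq2$. For a graded $S$-module $U$, let $K(U)=U\otimes\bigwedge(\xi_1,\dots,\xi_n)$ be the Koszul complex, with $\deg\xi_i=1$ and $\partial\xi_i=x_i$. The space $\Tor_i(U,\QQ)_m$ appears in its homology in degree $m-i$. So we can choose a direct sum $U$ of finite length modules with pure resolutions, concentrated in degrees $\geq2$, for which the graded dimension of $\HH(K(U))$ is $\lambda v$ with $\lambda>0$.

Choose $e\geq2$ such that all $x_i^e$ kill $U$, and set $\overline S=S/(x_1^e,\dots,x_n^e)$. For $\ell\geq1$, the square-zero extension $B_\ell=\overline S\oplus U^\ell$ is a finite dimensional graded-commutative algebra, equal to $\QQ$ in degree $0$ and to $0$ in degree $1$. By the realization theorem of Quillen and Sullivan, $B_\ell$ with zero differential is a rational model of a simply connected finite complex $Y_\ell$; see \cite{FHT}.

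Nonzero multiples of the classes $x_i\in H^2(Y_\ell;\QQ)$ are integral, and they classify a principal $T$-bundle $X_\ell\to Y_\ell$. The complex $K(B_\ell)=K(\overline S)\oplus K(U)^\ell$ computes the rational cohomology of $X_\ell$. Hence $b(X_\ell)/(\lambda\ell)$ tends to $v$.
\end{proof}

\begin{example}
The maximal torus of $SU(3)$ acts freely by translation, and
\[
b(SU(3))=\ee_0+\ee_3+\ee_5+\ee_8=\tfrac15(3\ee_0+5\ee_3+2\ee_8)+\tfrac15(2\ee_0+5\ee_5+3\ee_8).
\]
The summands are multiples of $\rho(0,3,8)$ and $\rho(0,5,8)$.
\end{example}

To prove Corollary~\ref{cor:toral} we must compare the first entry of a pure vector with the others. The estimate we need is a classical one for discrete Chebyshev polynomials, and we include a direct proof.

\begin{lemma}\label{lem:estimate}
Let $M\geq n$, and let $\mu\in\RR^{\{0,\dots,M\}}$ be orthogonal to all polynomials of degree less than $n$. Then
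\[
\binom{M+n}{n}\,\mu(0)^2\leq\binom Mn\sum_k\mu(k)^2.
\]
\end{lemma}

\begin{proof}
The polynomial $G(k)=\binom{k+n-1}{n-1}\binom{M-k}{n}$ has degree $2n-1$. Let $g\colon\ZZ\to\RR$ agree with $G$ on $[0,M-n]$ and vanish elsewhere. Because of the zeros of $G$, we have $g=G$ at all integers in $[1-n,M]$.

Let $\nabla g(k)=g(k)-g(k-1)$, and set $\nu=\nabla^ng$. Then $\nu$ is supported in $[0,M]$, and summation by parts shows that it is orthogonal to all polynomials of degree less than $n$. For $1\leq k\leq M$ it agrees with the polynomial $\nabla^nG$, which has degree $n-1$. At $k=0$ we have
\[
\nu(0)=\binom Mn\qquad\text{and}\qquad\nu(0)-\nabla^nG(0)=(-1)^{n-1}G(-n)=\binom{M+n}{n}.
\]
It follows that $\langle\mu,\nu\rangle=\binom{M+n}n\mu(0)$ and $\langle\nu,\nu\rangle=\binom{M+n}n\binom Mn$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toral}]
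Decompose $b(X)$ as in Theorem~\ref{thm:torus}. Every summand is supported in $[0,N]$, and at least one has a nonzero entry in degree $0$. Any such summand is a positive multiple of $\pi_{2,1}(0,d)$ for some $d$ with $d_0=0$ and $2d_n-n\leq N$. In particular, $n\leq d_n\leq M$.

By \eqref{eqn:HK}, Lemma~\ref{lem:estimate} applies to $\mu=\sum_i(-1)^i\pi(d)_{d_i}\ee_{d_i}$. Since $\sum|\mu(k)|\geq(\sum\mu(k)^2)^{1/2}$, the sum of the entries of the summand is at least $\bigl(\binom{M+n}n/\binom Mn\bigr)^{1/2}$ times its entry in degree $0$. The entries in degree $0$ add up to $b_0(X)\geq1$, which gives the first inequality.

For the second, set $y_k=(2k+1)/(2M+1)$. Then
\[
\binom{M+n}n\Big/\binom Mn=\prod_{k=0}^{n-1}\frac{1+y_k}{1-y_k}\geq\exp\Bigl(2\sum_{k=0}^{n-1}y_k\Bigr)=\exp\Bigl(\frac{2n^2}{2M+1}\Bigr),
\]
and $2M+1\leq N+n+1$.
\end{proof}

\end{document}
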